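\documentclass{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\let\wh\widehat
\def\CC{\mathbf{C}}\def\QQ{\mathbf{Q}}\def\RR{\mathbf{R}}
\def\ZZ{\mathbf{Z}}\def\PP{\mathbf{P}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cY{\mathcal{Y}}
\def\DM{\mathrm{DM}}

\begin{document}

\title{Cohen--Macaulay filtrations and connections with irregular singularities}
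\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every holonomic algebraic $\cD$-module on a smooth quasi-projective complex variety has a good filtration whose graded module is Cohen--Macaulay. No regularity is assumed. The same holds for the Weyl algebra with its Bernstein filtration. The filtration comes from a non-archimedean analogue of the harmonic metric, obtained by minimizing a Chern number. We also obtain a Birkhoff--Grothendieck normal form for flat connections on affine space.
\end{abstract}
\keywords{Holonomic module, good filtration, irregular singularity, Higgs sheaf, harmonic metric}
\maketitle

\section{Statement of the results}\label{sec:statement}

Let $X$ be a smooth quasi-projective complex variety of dimension $n$, let $\cD_X$ be its sheaf of algebraic differential operators, filtered by the order, and let $\cM$ be a holonomic $\cD_X$-module. A good filtration $F$ of $\cM$ defines a coherent sheaf $\gr^F\cM$ on $T^*X$, with support of dimension $n$. We say that $F$ is \emph{Cohen--Macaulay} if this sheaf is so. Holonomicity means that $\mathcal{E}xt^i(\cM,\cD_X)=0$ for $i\neq n$, and the Cohen--Macaulay filtrations are those for which this vanishing passes to the graded module. Equivalently, the filtered dual of $(\cM,F)$ is again a filtered module (see \cite{BSY}).

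One can always choose $F$ so that $\gr^F\cM$ has no embedded component \cite[App.~IV]{Bj93}. The question whether one can choose it Cohen--Macaulay goes back, as far as we know, to Bj\"ork (cf.\ \cite{Bj89}). The answer is positive when $\cM$ underlies a Hodge module, by a theorem of M.~Saito \cite[5.1.13]{Saito}.

A general simple module has no Hodge filtration, but it has a harmonic metric. For irregular connections this was shown by Sabbah \cite{Sa99} on curves, after Simpson \cite{Si90} in the regular case, and by Mochizuki \cite{Mo11} in any dimension. The metric is enough for the Hard Lefschetz and decomposition theorems. It also deforms $\cM$ to a sheaf on $T^*X$. However, the isomorphism class of the module varies along this deformation, which therefore gives no filtration of $\cM$. The irregular Hodge filtrations of \cite{ESY,Sa18} are defined for special modules only. We show that the Cohen--Macaulay property can nevertheless always be achieved.

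\begin{theorem}\label{th:main}
Every holonomic $\cD_X$-module has a Cohen--Macaulay good filtration.
\end{theorem}

This will be deduced from a statement on the Weyl algebra $\cA_n=\CC[x]\langle\partial\rangle$ with its Bernstein filtration, for which each $x_i$ and each $\partial_i$ has degree one.

\begin{theorem}\label{th:weyl}
Let $M$ be a holonomic $\cA_n$-module.
\begin{enumerate}
\item $M$ has a good filtration $F$, relative to the Bernstein filtration, such that $\gr^FM$ is a Cohen--Macaulay $\CC[x,\xi]$-module.
\item Assume that $M$ is simple and $n\geq2$. Let $q_1,\dots,q_s\in\cA_n$ have degree $\leq2$, with $[q_i,q_j]\in\CC q_1+\dots+\CC q_{j-1}$ for $i<j$. Assume that each $q_j$ acts on $M$ either locally nilpotently or diagonalizably with integral eigenvalues. Then $F$ can be chosen such that $q_jF_l\subset F_l$ for all $j$ and $l$.
\end{enumerate}
\end{theorem}

The first part amounts to a normal form for connections. Let $H\subset\PP^n$ be the hyperplane at infinity. We say that an algebraic flat bundle on $\CC^n$ has \emph{Poincar\'e rank $\leq m$} if, at the generic point of $H$, it has a lattice stable under the operators $x_1^{1-m}\nabla_{\partial_k}$.

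\begin{theorem}\label{th:birkhoff}
Let $(V,\nabla)$ be an algebraic flat bundle on $\CC^n$ of Poincar\'e rank $\leq m$, where $m\geq1$ is an integer. There exist a basis $e_1,\dots,e_r$ of $V$ over $\CC[x]$ and integers $w_1,\dots,w_r$ such that
\[
\nabla_{\partial_k}e_j=\sum_i\Gamma^k_{ij}e_i,\qquad\deg\Gamma^k_{ij}\leq m-1+w_j-w_i.
\]
\end{theorem}

For $n=1$ this is the theorem of Birkhoff and Grothendieck. For $n\geq2$ the splitting is forced by a second Chern number, through the following result. Filtered sheaves and their discriminant $\Delta$ are recalled in \S\ref{sub:filtered}.

\begin{theorem}\label{th:simpson}
Let $(V,\nabla)$ be an irreducible algebraic flat bundle on a smooth connected quasi-projective variety $U$ of dimension $n\geq2$. There exist a smooth compactification $Y$ of $U$ with simple normal crossing boundary, an ample class $A$ on $Y$, and a finite filtration $(F^p)_{p\in\QQ}$ of $V$ by saturated subsheaves, with the following properties:
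\begin{enumerate}
\item $\nabla F^p\subset F^{p-1}\otimes\Omega^1_U$;
\item the reflexive hull of $(\gr_FV,\gr\nabla)$ extends to an $A$-semistable filtered sheaf on $Y$ with a \emph{logarithmic} Higgs field and with $\Delta\cdot A^{n-2}=0$.
\end{enumerate}
\end{theorem}

To prove these results we consider $\lambda\nabla$ on a toroidal blow-up of $Y\times\PP^1$. The fibre over $\lambda=0$ has components at each scale where $\lambda$ balances a difference of irregular values. In \S\ref{sec:construction} we extend $V$ across this fibre, by means of a family $\nu$ of non-archimedean norms, in such a way that
\begin{enumerate}[(a)]
\item on each component, $\lambda\nabla$ induces a wild Higgs sheaf without turning points;
\item these Higgs sheaves are semistable;
\item their discriminants vanish.
\end{enumerate}
Property (b) is the Euler--Lagrange equation of a minimization problem. Property (c) holds because the discriminants are nonnegative, by Mochizuki's Bogomolov--Gieseker inequality, and add up to zero. Theorems \ref{th:birkhoff} and \ref{th:simpson} follow in \S\ref{sec:split}. In \S\S\ref{sec:first}--\ref{sec:continued} we show that an extremal filtration remains extremal, hence Cohen--Macaulay, when it is degenerated to an invariant one.

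\begin{remarks}\label{rem:intro}
\begin{enumerate}
\item For regular connections on curves, filtrations as in theorem \ref{th:simpson} were constructed by Simpson \cite{Si10}, by the method of Langton \cite{Langton}. See \cite{La14,LSZ} for higher dimension. Our minimization is a variational form of their procedure. Rescaling the irregular values and passing to a regular limit is the idea behind the irregular Hodge filtration \cite{ESY,Sa18}.
\item The argument is global and uses the algebraicity of $\cM$. We make no assertion on analytic or formal $\cD$-modules, nor on uniqueness of $F$.
\item It is enough to prove theorems \ref{th:main}, \ref{th:weyl}(1) and \ref{th:birkhoff} for simple objects. Indeed, let $0\to\cM'\to\cM\to\cM''\to0$ be exact, with good filtrations $F'$ on $\cM'$ and $F''$ on $\cM''$. Choose a good filtration $F$ of $\cM$ inducing $F''$. For $c\gg0$ the filtration $F_\bullet+F'_{\bullet+c}$ induces $F'_{\bullet+c}$ and $F''$, and an extension of Cohen--Macaulay modules of dimension $n$ is Cohen--Macaulay. For theorem \ref{th:birkhoff}, lift a basis of the quotient and add a large constant to its weights.
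\end{enumerate}
\end{remarks}

\begin{proof}[Proof of theorem \ref{th:main}, assuming theorem \ref{th:weyl}]
As $\cM$ extends holonomically to a smooth compactification, we may assume that $X$ is projective and $\cM$ is simple. Choose an embedding $i:X\hookrightarrow\PP^N$, $N\geq1$, whose ideal sheaf is generated by quadrics $q_1,\dots,q_{s-1}$. Put $q_s=\sum x_j\partial_j$.

The sections of the pull-back of $i_+\cM$ to $\CC^{N+1}-\{0\}$ form a holonomic $\cA_{N+1}$-module $\bigoplus_k\Gamma(\PP^N,i_+\cM(k))$. The operator $q_s$ acts by $k$ on the $k$-th summand, and the quadrics act locally nilpotently. Some simple subquotient $M=\bigoplus M_k$ still defines the sheaf $i_+\cM$ on $\PP^N$. Let $F$ be the filtration of $M$ given by theorem \ref{th:weyl}(2). It is graded, and we put
\[
F'_jM=\bigoplus_kF_{k+2j}M_k.
\]
The coordinates preserve $F'_j$, the derivations send it to $F'_{j+1}$, and the quadrics $q_1,\dots,q_{s-1}$ send it to $F'_{j-1}$. The module $\gr^{F'}M$ is an extension of the two direct summands of $\bigoplus\gr^F_lM_k$ defined by the parity of $l-k$. It is thus Cohen--Macaulay. On the chart $\{x_0\neq0\}$ we have $\gr^{F'}M[1/x_0]=\CC[x_0^{\pm1}]\otimes\gr^{F'}i_+\cM$, and similarly on the other charts. Hence $F'$ induces a Cohen--Macaulay good filtration of $i_+\cM$.

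The ideal of $X$ lowers this filtration by one, so it is the direct image of a good filtration of $\cM$ (cf.\ \cite[3.2.6]{Saito}). Indeed, write locally $i_+\cM=\bigoplus\cM\partial_t^\alpha$, where $X=\{t=0\}$. The operators $t_j\partial_{t_j}$ preserve $F'$, so $F'$ is compatible with this sum. The actions of $t_j$ and $\partial_{t_j}$ then give $F'_l(\cM\partial_t^\alpha)=(F'_{l-|\alpha|}\cM)\partial_t^\alpha$. Thus $\gr^{F'}i_+\cM$ is locally a polynomial extension of $\gr^{F'}\cM$, and the latter is Cohen--Macaulay.
\end{proof}

\begin{corollary}
After a linear symplectic change of generators of $\cA_n$, a simple holonomic module of multiplicity $r$ is isomorphic to $\CC[x]^r$ with a flat connection whose matrices have degree $\leq r$.
\end{corollary}

\begin{proof}
By \S\ref{sub:generic}, theorem \ref{th:birkhoff} applies with $m=2$. Order the weights increasingly. If $w_{i+1}-w_i\geq2$, then $e_1,\dots,e_i$ span a submodule. Hence $w_r-w_1\leq r-1$.
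\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{}\label{sub:norms}
Let $K\supset\CC$ be a field with a discrete or trivial valuation $v:K^*\to\QQ$, trivial on $\CC$. A \emph{norm} on a finite-dimensional $K$-vector space is a function of the form
\[
\nu\Bigl(\sum f_ie_i\Bigr)=\min_i\bigl(v(f_i)+w_i\bigr).
\]
The basis $(e_i)$ is then called \emph{orthogonal}, and orthogonal direct sums are defined similarly. The weights $w_i$ are rational unless otherwise stated. An additive operator $T$ has \emph{valuation $\geq c$} if $\nu(Tu)\geq\nu(u)+c$ for all $u$.

We use the following standard facts. Norms induce norms on subquotients, on determinants and after extension of scalars. Two norms have a common orthogonal basis, so their difference is bounded. A basis is orthogonal if and only if $\nu(e_1\wedge\dots\wedge e_r)=\sum\nu(e_i)$. Norms over $K$ and over its completion correspond bijectively. Finally, as all ramification is tame, invariant norms descend along finite Galois extensions.

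Let $\rho$ be an integer with $v(K^*)\subset\frac1\rho\ZZ$. Let $\psi:\RR\to\RR$ be nondecreasing, with $\psi(0)=0$ and $\psi(t+1/\rho)=\psi(t)+1/\rho$. Then $\psi\circ\nu$ is a norm, possibly with real weights, which we call a \emph{reindexing} of $\nu$. Orthogonal bases and sums remain orthogonal. An operator of valuation $\geq c$, with $c\in\frac1\rho\ZZ$, keeps this property.

\subsection{}\label{sub:filtered}
Let $Z$ be smooth and projective, and let $B=\bigcup B_i$ be a simple normal crossing divisor. A \emph{filtered sheaf} $E$ on $(Z,B)$ is a reflexive sheaf on $Z-B$ together with a norm on its generic fibre for each valuation $\ord_{B_i}$. On a surface, this is a filtered bundle in the sense of \cite{Mo21}.

On a smooth finite cover of $Z$ with sufficiently divisible ramification along $B$, the sections of nonnegative norms form a reflexive sheaf. The Chern character of $E$ is that of this sheaf, pushed forward and divided by the degree of the cover. We put $\Delta=c_1^2-2r\ch_2$, where $r$ is the rank. This class does not change when constants are added to the norms.

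Let $E_0$ be the sheaf on $Z$ of sections of nonnegative norms. For $w\in[0,1[$, let $\Gr^i_w$ be its graded piece of weight $w$ on $B_i$. Let $r^C_{w,w'}$ be the ranks of its bigraded pieces along the components $C$ of the $B_i\cap B_j$, $i<j$. Then (see \cite[\S3.1]{Mo06})
\begin{equation}\label{eq:chern}
\begin{aligned}
c_1(E)&=c_1(E_0)+\sum w\rk(\Gr^i_w)\,B_i,\\
\ch_2(E)&=\ch_2(E_0)+\sum w\,c_1(\Gr^i_w)+\frac12\sum w^2\rk(\Gr^i_w)\,B_i^2+\sum ww'\,r^C_{w,w'}\,C.
\end{aligned}
\end{equation}
These formulas serve as a definition for real weights. They remain valid when weights merge or reach $1$.

Fix $\rho$ and some of the components $B_i$. The filtered sheaves obtained from $E$ by reindexing along these components form the \emph{cell} of $E$. It is parametrized by a product of simplices $0\leq\psi(t_1)\leq\dots\leq\psi(t_k)\leq1/\rho$, where the $t_j$ represent the nonzero classes of weights modulo $1/\rho$.

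\begin{lemma}\label{lem:cell}
Fix also the norms along the other components, and a rational cycle class $\gamma$ of dimension two. The minimum of $\Delta\cdot\gamma$ on a cell is attained at a rational point, and it belongs to a discrete subgroup of $\QQ$ which does not depend on the cell.
\end{lemma}

\begin{proof}
By \eqref{eq:chern}, $\Delta\cdot\gamma$ is a polynomial of degree $\leq2$ on the cell. Its coefficients have bounded denominators, and its quadratic part belongs to a finite set. Choose a minimum point in a face of smallest possible dimension. It is the only critical point on the affine span of this face, since otherwise we could move it to a smaller face. It therefore solves an invertible linear system whose matrix belongs to a finite set and whose right-hand side has bounded denominators.
\end{proof}

\subsection{}\label{sub:mochizuki}
A germ of meromorphic function with poles on $B$ will be called \emph{monomial} if it is holomorphic, or if its inverse is a unit times a monomial in the equations of $B$. A finite set $I$ of germs is \emph{quasi-good} if the differences of its elements are monomial, with totally ordered polar divisors. It is \emph{good} if, moreover, its elements are monomial. Elements with holomorphic difference are identified.

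A filtered bundle with a flat connection $\nabla$ is \emph{good} if the following holds at each point, after a ramification along $B$. There is a good set $I$ of \emph{irregular values} and a $\nabla$-stable formal decomposition $\bigoplus_{a\in I}V_a$. Each lattice of the filtered bundle is the direct sum of its intersections with the $V_a$, and $\nabla-da$ is logarithmic on the intersection with $V_a$. The definition for Higgs fields is the same. We will use three results of Mochizuki.

\begin{enumerate}[(M1)]
\item (\cite[\S2.7, \S14.3, th.~16.2.1]{Mo11}; see also \cite{Ke}.) Let $V$ be an algebraic flat bundle on $Z-B$. There is a projective modification $(Y,D)\to(Z,B)$, which is an isomorphism over $Z-B$, with $Y$ smooth and $D$ a simple normal crossing divisor, on which the Deligne--Malgrange extension $V^{\DM}$ is a good filtered bundle with real weights. The irregular values at a point also serve at nearby points. For any ample $A$ one has $\Delta(V^{\DM})\cdot A^{n-2}=0$, where $n=\dim Y$.
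\item (\cite[th.~6.1 and th.~1.1]{Mo21}.) An $A$-stable good filtered bundle, with a flat connection or a Higgs field, satisfies $\Delta\cdot A^{n-2}\geq0$. In the Higgs case, if $c_1\cdot A^{n-1}=\ch_2\cdot A^{n-2}=0$, it has a pluriharmonic metric whose orders of growth define its norms.
\item (\cite[prop.~13.2.1]{Mo11}, \cite[prop.~3.8]{Mo21}.) A semistable torsion-free or filtered sheaf with a meromorphic Higgs field remains semistable on a general complete intersection of suitable large degree.
\end{enumerate}

\begin{lemma}\label{lem:BG}
Let $G$ be a torsion-free sheaf on $Z$, with a Higgs field $\theta$ having poles on $B$. Assume that, locally on $Z$, there is a finite set $J$ of meromorphic functions, quasi-good at each point, such that each formal completion of $G$ is a direct sum of Higgs submodules on which $\theta-d\alpha$ is logarithmic for some $\alpha\in J$. If $(G,\theta)$ is $A$-semistable, then $\Delta(G)\cdot A^{n-2}\geq0$.
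\end{lemma}

\begin{proof}
By (M3) we may assume that $Z$ is a surface. For a general logarithmic vector field $\xi$, the summands attached to distinct elements of $J$ have no eigenvalue of $\theta(\xi)$ in common. The hypothesis therefore passes to saturated invariant subsheaves, to the corresponding quotients and to double duals. If the $G_j$ are the Jordan--H\"older factors of $G$, the Hodge index theorem gives $\Delta(G)/\rk G\geq\sum\Delta(G_j^{**})/\rk G_j$. So we may assume that $G$ is stable and locally free.

Let $\sigma$ be a sequence of blow-ups at points of $B$ which makes all the elements of the sets $J$ monomial. Then $\sigma^*G$, with integral weights, is a good filtered Higgs bundle. Let $A'$ be ample on the blow-up. The $\sigma^*A$-slopes of invariant subsheaves of smaller rank stay below that of $\sigma^*G$ by a fixed amount, and their $A'$-slopes are bounded above. Hence $\sigma^*G$ is stable for $\sigma^*A+\varepsilon A'$ if $\varepsilon>0$ is small, and (M2) applies.
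\end{proof}

\begin{lemma}\label{lem:trivial}
Assume that $Z-B=\CC^n$ with $n\geq2$. Let $E$ be a filtered sheaf with trivial filtered determinant and with a nilpotent logarithmic Higgs field. If $E$ is $A$-semistable and $\ch_2(E)\cdot A^{n-2}\geq0$, then $E$ is the trivial bundle $\cO_Z^r$, with weights zero.
\end{lemma}

\begin{proof}
Let $S$ be a general complete intersection surface as in (M3). Let the $E_j$ be the reflexive hulls of the Jordan--H\"older factors of $E_{|S}$. They have degree zero, so $\ch_2(E_j)\leq0$ by (M2) and the Hodge index theorem. On the other hand $0\leq\ch_2(E_{|S})\leq\sum\ch_2(E_j)$. All these inequalities are thus equalities. It follows that $E_{|S}$ is a successive extension of the $E_j$, and that each $E_j$ has a pluriharmonic metric.

The corresponding flat bundle is trivial, because $S\cap\CC^n$ is simply connected by the Lefschetz theorem \cite[II.5.1]{GM}. Let $u$ be a nonzero horizontal section, and restrict it to a curve. The function $\log|u|$ is subharmonic. Since $\theta$ is nilpotent, it is bounded for the Poincar\'e metric near a puncture \cite[th.~1]{Si90}, so $\log|u|=O(\log|\log|z||)$ there. Hence $|u|$ is constant. The metric is therefore horizontal, and $E_j$ is trivial with weights zero.

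As $S$ meets every $B_i$, the weights of $E$ are integers, and we regard $E$ as a reflexive sheaf on $Z$. Its restriction to $S$ is trivial because $H^1(S,\cO_S)=0$. We conclude by Horrocks' argument. Let $Z'\subset Z''$ be consecutive general complete intersections between $S$ and $Z$, with $E_{|Z'}$ trivial. Then $H^1(Z',E(-jZ'))=0$ for $j\geq0$, and $H^1(Z'',E(-jZ'))=0$ for $j\gg0$ by reflexivity. By descending induction $H^1(Z'',E(-Z'))=0$. A frame on $Z'$ thus lifts to $Z''$, and the lift is a frame since $\det E$ is trivial.
\end{proof}

\section{Construction of the norms $\nu$}\label{sec:construction}

In this section $(V,\nabla)$ is irreducible of rank $r$, the pair $(Y,D)$ is given by (M1), and $n=\dim Y\geq2$. We put $K=\CC(Y)$ and denote by $V_K$ the generic fibre of $V$. We fix a divisor $P=\sum m_iD_i$, with integers $m_i\geq1$, which bounds the poles of all the irregular values.

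\subsection{}\label{sub:DM}
We first make the weights of $V^{\DM}$ rational (compare \cite[lemma~3.3]{AHL}). If $\rho$ is divisible by the ramification indices, every element of the cell of $V^{\DM}$ is good. It is also stable, as $V$ is irreducible. For an ample class $A$, the function $\Delta\cdot A^{n-2}$ on the cell is thus a nonnegative rational polynomial of degree $\leq2$, which vanishes at $V^{\DM}$. On the open face containing $V^{\DM}$, its zero set is its critical set, which is defined by rational affine equations. The common zero set, for all $A$, therefore has a rational point. From now on $V^{\DM}$ denotes such a point.

\subsection{}\label{sub:model}
Let $\lambda$ be the coordinate on $\PP^1$. Consider the cone complex of $Y\times\PP^1$ with the divisor $(D\times\PP^1)\cup(Y\times\{0\})$, with coordinates $s_i,s_\lambda\geq0$. Cut it by the hyperplanes $s_\lambda=\sum\kappa_is_i$, where $\kappa$ is either $(m_i)$ or the rational polar multi-order, extended by zero, of a difference of irregular values at some point. These hyperplanes are finite in number. The cones of the regions $s_\lambda=0$ and $s_\lambda\geq\sum m_is_i$ are regular and are not cut.

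Choose a projective regular subdivision which leaves the regular cones unchanged \cite{KKMS}. It defines a smooth projective variety $\cY\to Y\times\PP^1$, isomorphic to $Y\times\PP^1$ over $\lambda\neq0$, to which the action of $\CC^*$ on $\lambda$ lifts.

The components of the fibre $\lambda=0$ correspond to the rays with $s_\lambda>0$. Such a ray defines a monomial valuation $v$ of $K$, with $v(z_i)=s_i/s_\lambda$ for a local equation $z_i$ of $D_i$. The order along the component is proportional to the valuation $\sum f_k\lambda^k\mapsto\min(v(f_k)+k)$. Let $\Sigma$ be the finite set of these valuations $v$. It contains the trivial valuation $o$. The component of $o$ is isomorphic to $Y$, and its neighbours are the components of the valuations $v_i=\ord_{D_i}/m_i$.

For $N\geq1$, let $Y_N\to Y$ be a smooth Galois Kawamata cover, ramified to the order $N$ along each $D_i$ \cite[th.~1-1-1]{KMM}. The rest of its branch locus has normal crossings with $D$. Put $\lambda=\tau^N$, and let $\cY_N$ be the normalization of $\cY$ in $\CC(Y_N)(\tau)$. It is obtained from $Y_N\times\PP^1$ by the same subdivision. Hence it is smooth with simple normal crossing boundary, and the group $\mathbf{G}=\Gal(Y_N/Y)\times\CC^*$ acts on it. We always take $N$ sufficiently divisible. The choice of the hyperplanes gives the following property.
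\begin{enumerate}
\item[$(*)$] Let $a\neq b$ be irregular values. At any point of $\cY_N$ over $\lambda=0$, the function $\lambda(a-b)$ is a unit times a monomial whose exponents are all $\geq0$ or all $\leq0$.
\end{enumerate}

Let $\nu=(\nu_v)_{v\in\Sigma}$ be a family of norms on $V_K$, where $\nu_v$ is relative to $v$. We extend them by $\nu_v(\sum u_k\lambda^k)=\min(\nu_v(u_k)+k)$. Together with the norms of $V^{\DM}$ along the horizontal components, they define a filtered sheaf on $\cY$. We denote its characteristic classes by $\Delta(\nu)$ and $\ch_2(\nu)$, and the associated reflexive sheaf on $\cY_N$ by $\cE$.

Conversely, any $\mathbf{G}$-invariant family of norms along the components of $\tau=0$ comes from such a $\nu$. This follows from Galois descent and from the fact that each term of $\sum u_k\lambda^k$ is a $\CC$-linear combination of translates of the sum.

\subsection{}\label{sub:admissible}
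Let $v\in\Sigma$ be nontrivial. It is divisorial, so the Levelt--Turrittin theorem gives a finite Galois extension $L$ of the completion of $K$ at $v$ and a horizontal decomposition
\[
V_K\otimes L=\bigoplus_aV_a.
\]
Here the elements $a\in L$ are taken modulo the valuation ring. Each $V_a$ has a norm for which $\nabla_\xi-\xi(a)$ has valuation $\geq0$ for all logarithmic vector fields $\xi$ of $(Y,D)$. The Euler field $\xi_v=\sum v(z_i)z_i\partial_{z_i}$ satisfies $v(\xi_vf-v(f)f)>v(f)$ for $f\neq0$. Consequently there is no nonzero horizontal map between summands of types $a$ and $b$ if $v(a-b)<0$. In particular, over a common extension, this decomposition agrees with the one deduced from (M1) at any point of the centre of $v$.

The relation $v(a-b)\geq-1$ defines the \emph{coarse classes}, and the relation $v(a-b)>-1$ defines the \emph{fine classes}. We write $V_C=\bigoplus_{a\in C}V_a$. We say that $\nu_v$ is \emph{admissible} if
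\begin{enumerate}
\item the decomposition $\bigoplus V_C$ into coarse classes is orthogonal;
\item on $V_C$, the operators $\nabla_\xi-\xi(a)$, for $a\in C$ and $\xi$ logarithmic, have valuation $\geq-1$.
\end{enumerate}
The norm $\nu_o$ is admissible if all $\nabla_\xi$ have valuation $\geq-1$, which is Griffiths transversality. A family is admissible if all its members are. No condition relates different valuations.

Admissible families exist: take the trivial norm for $o$ and, for $v\neq o$, a Galois-invariant direct sum of logarithmic lattices of the $V_a$. If $\rho$ is sufficiently divisible, reindexing preserves admissibility.

\begin{lemma}\label{lem:fine}
For an admissible norm, the decomposition into fine classes is orthogonal.
\end{lemma}

\begin{proof}
Fix $a$ in a coarse class $C$. The operator $\lambda(\nabla_{\xi_v}-\xi_va)$ induces a linear endomorphism $T$ of the graded space $\gr V_C$ of the norm. Let $c\subset C$ be a fine class and let $b\in c$. On $V_c$ the operator $\lambda(\nabla_{\xi_v}-\xi_vb)$ has positive valuation for some norm, so its powers tend to zero for every norm. Hence the only eigenvalue of $T$ on the subspace $\gr V_c$ is the residue class of $\lambda\xi_v(b-a)$. These eigenvalues are distinct for distinct $c$, so the sum of the $\gr V_c$ is direct.
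\end{proof}

\begin{lemma}\label{lem:local}
Let $\nu$ be admissible and let $y\in\cY_N$ be a closed point over $\lambda=0$. Say that two irregular values $a,b$ at its image in $Y_N$ are equivalent if $\lambda(a-b)$ is regular at $y$. Then the formal decomposition of $V$ induces a decomposition $\wh\cE_y=\bigoplus_c\wh\cE_c$ indexed by the equivalence classes, and $\lambda(\nabla-da)$ is logarithmic on $\wh\cE_c$ for $a\in c$.
\end{lemma}

Here and below, differentials are relative to $\PP^1$. Over $Y-D$ the only irregular value is $0$.

\begin{proof}
As $\wh\cE_y$ is reflexive, it is enough to check that the projectors and the operators $\lambda(\nabla_\xi-\xi a)$ preserve it at the generic point of each boundary component through $y$. For a horizontal component, this follows from the goodness of $V^{\DM}$. If $y$ lies on the component of $o$, all the functions $\lambda a$ are regular at $y$. There is then a single class, and the assertion is the admissibility of $\nu_o$. For a component with valuation $v\neq o$, property $(*)$ shows that each class $c$ is a union of fine classes and is contained in a coarse class. We conclude by lemma \ref{lem:fine} and admissibility.
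\end{proof}

\subsection{}\label{sub:higgs}
Let $\nu$ be admissible, and let $W$ be a component of $\tau=0$, with valuation $v$ and boundary $B$. The sheaf $G_W=\cE_{|W}$ is torsion-free. The relative logarithmic tangent bundle of $\cY_N$ restricts to $T_W(-\log B)$.

For a coarse class $C$, let $a_C$ be the mean of its elements, weighted by the ranks of the $V_a$. If $v=o$, take a single class and $a_C=0$. The operator $\lambda(\nabla-\bigoplus da_C)$ is Galois-invariant and integrable, and it preserves $\cE$ at the generic point of $W$. Its reduction is a rational Higgs field $\theta_W$ on $G_W$, independent of the choice of the representatives $a$. By lemma \ref{lem:local}, $\theta_W-d\alpha$ is logarithmic on $\wh\cE_{c|W}$, where
\[
\alpha=\lambda(a-a_C)_{|W},\qquad a\in c\subset C.
\]
For a fixed $C$, these functions form a quasi-good set, by $(*)$.

The projectors onto the $V_C$ are permuted by the Galois group. Their reductions therefore span a separable algebra of endomorphisms of the generic fibre of $G_W$, defined over $\CC(W)$. By lemma \ref{lem:local} this algebra splits over each completed local ring of $W$, and its idempotents preserve the completion of $G_W$. The normalization of $W$ in this algebra is thus \'etale, and $G_W$ is a module over it. Hence, on a finite \'etale Galois cover of $W$, we have a decomposition of Higgs sheaves
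\begin{equation}\label{eq:etale}
G_W=\bigoplus_CG_C,
\end{equation}
in which each $G_C$ satisfies the local hypothesis of lemma \ref{lem:BG}.

\subsection{}
We now choose $\nu$. The number $\Delta(\nu)\cdot\gamma$ plays the role of Donaldson's functional.

\begin{lemma}\label{lem:min}
Let $\gamma$ be a product of $n-1$ rational nef divisor classes on $\cY$. On the set of admissible families, $\Delta(\nu)\cdot\gamma$ is bounded below and attains its minimum.
\end{lemma}

\begin{proof}
By lemma \ref{lem:cell} it is enough to find a lower bound. We may assume that $\gamma$ is not numerically trivial, and we adapt an argument of Nitsure \cite{Ni}. Admissibility bounds the poles of $\nabla$. Hence there is a line bundle $\cL$ on $\cY$, independent of $\nu$ and $N$, such that $\nabla$ may be viewed as a map from $\cE$ to a direct sum of copies of $\cE\otimes\cL$.

Let $A$ be ample. Compute slopes $\mu$ with the class $A\gamma$, dividing all intersection numbers by the degree of $\cY_N\to\cY$. A proper step $\cE'$ of the Harder--Narasimhan filtration of the sheaf $\cE$ is $\mathbf{G}$-invariant, so it comes from a proper subspace of $V_K$. As $V$ is irreducible, $\nabla$ induces a nonzero linear map $\cE'\to(\cE/\cE')\otimes\cL$. Consecutive slopes thus differ by at most $\mu(\cL)$, and $\mu_{\max}-\mu_{\min}$ is bounded independently of $\nu$. The result follows from Bogomolov's inequality in the form \cite[th.~5.1]{La04}
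\[
(A^2\gamma)(\Delta\cdot\gamma)+r^2(\mu_{\max}-\mu)(\mu-\mu_{\min})\geq0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:harmonic}
Let $A$ be a rational ample class on $\cY$, and let $\nu$ minimize $\Delta(\nu)\cdot A^{n-1}$ among admissible families. Then, for each $W$, the Higgs sheaf $(G_W,\theta_W)$ is $A$-semistable and $\Delta(G_W)\cdot A^{n-2}=0$.
\end{proposition}

\begin{proof}
Assume that $G_W$ is not semistable, and let $S$ be its maximal destabilizing Higgs subsheaf. On the \'etale cover, $S$ is still maximal destabilizing, so it is compatible with \eqref{eq:etale}. At the generic point of $W$, consider the chain of lattices
\[
\cE\supset\cE'\supset\cE(-W),\qquad\cE'/\cE(-W)=S.
\]
Give the weight $0$ to $G_W/S$ and a small rational weight $\varepsilon>0$ to $S$. Do the same along the conjugates of $W$. The resulting norms are $\mathbf{G}$-invariant, because $S$ is unique and $\CC^*$ only rescales $\theta_W$. They therefore define a family $\nu^\varepsilon$. It is admissible, since the projectors and the operator defining $\theta_W$ preserve $\cE$ and $\cE'$. By \eqref{eq:chern}, the derivative of $\Delta(\nu^\varepsilon)\cdot A^{n-1}$ at $\varepsilon=0$ is a positive multiple of
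\[
\bigl(\rk(S)\,c_1(G_W)-r\,c_1(S)\bigr)\cdot A^{n-1}<0.
\]
This contradicts minimality.

The summands $G_C$ are thus semistable of the same slope. Lemma \ref{lem:BG} and the Hodge index theorem give $\Delta(G_W)\cdot A^{n-2}\geq0$. Write the divisor $\tau=0$ as $\sum k_WW$, with $k_W>0$. It is equivalent to the fibre $\tau=1$, on which $\cE$ is the bundle defined by $V^{\DM}$. As $\cE$ is torsion-free, its Chern classes commute with restriction to divisors. Hence
\[
\sum_Wk_W\,\Delta(G_W)\cdot A^{n-2}=\Delta(\cE_{|\tau=1})\cdot A^{n-2}=0
\]
by \S\ref{sub:DM}, and each term vanishes.
\end{proof}

\section{Proof of theorems \ref{th:birkhoff} and \ref{th:simpson}}\label{sec:split}

\subsection{}\label{sub:main}
Let $\nu_o$ and $\nu_i$ be any norms relative to $o$ and to the $v_i$. The subspaces $\{\nu_o\geq p\}$ define a filtration $F^p$ of $V$ by saturated subsheaves. For $c\in\frac1N\ZZ$, let $V^c$ on $Y$ and $V^c_N$ on $Y_N$ be the reflexive sheaves of sections such that $\nu_i\geq c$ for all $i$. Then $V_N^c=V^0_N(-cP)$, and $V^c$ is the invariant part of the direct image of $V_N^c$. Put
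\begin{equation}\label{eq:G}
G=\bigoplus_p\gr_F^pV_N^p.
\end{equation}
Denote by $\gr V$ the filtered sheaf on $Y$ formed by the reflexive hull of $\bigoplus\gr^p_FV$, where the $p$-th summand has along $D_i$ the norm induced by $m_i(\nu_i-p)$. The reflexive sheaf on $Y_N$ associated with $\gr V$ is $G^{**}$.

Take now $\nu$ as in proposition \ref{prop:harmonic}, and let $W=Y_N$ be the component of $o$. The region $s_\lambda\geq\sum m_is_i$ defines a neighbourhood of $W$ which is the total space of a line bundle on $Y_N$. Its fibre coordinate is $t=\tau/f$, where $f$ is a local equation of $P/N$. The sections of $\cE$ on it are $\bigoplus_pF^pV_N^p\,\lambda^{-p}$. Reducing modulo $t$, we find $G_W=G$. The field $\theta_W=\gr\nabla$ is logarithmic, and it is nilpotent because it lowers $p$.

Thus $G^{**}$ and $\gr V$ are semistable. Lemma \ref{lem:BG} gives
\[
0\leq\Delta(G^{**})\cdot A^{n-2}\leq\Delta(G)\cdot A^{n-2}=0,
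\]
which proves theorem \ref{th:simpson}.\qed

\subsection{}
Assume from now on that $Y-D=\CC^n$, that the identity of $\CC^n$ extends to a morphism $\pi:Y\to\PP^n$, and that $P=m\pi^*H$. We call a norm \emph{normalized} if it gives the value $0$ to a generator of the $\CC[x]$-module $\det V$. This can be achieved by adding a constant, which affects neither admissibility nor $\Delta$. We normalize all the norms, including those of $V^{\DM}$.

\begin{lemma}\label{lem:split}
Let $\nu_o$ and the $\nu_i$ be normalized. Assume that $\gr V$ is $A$-semistable for some nilpotent logarithmic Higgs field, and that $\ch_2(G)\cdot A^{n-2}\geq0$. Then $V$ has a basis over $\CC[x]$ which is orthogonal for $\nu_o$ and for all the $\nu_i$.
\end{lemma}

The connection plays no role here, so the lemma also applies to $Y=\PP^n$.

\begin{proof}
The class $\ch_2(G^{**})-\ch_2(G)$ is the codimension-two cycle of $G^{**}/G$, which is effective. Lemma \ref{lem:trivial} thus shows that $\gr V$ is trivial. It follows that $\ch_2(G^{**})=0$, so $G=G^{**}$ over an open set $Y^\circ\subset Y$ whose complement has codimension $\geq3$. Each summand of $\gr V$ is trivial too. The $p$-th one therefore has a basis which is orthogonal, with weights $p$, for the norms induced by all the $\nu_i$. Twisting and taking invariants, we get on $Y^\circ$
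\[
\gr_F^qV^p\simeq\cO_Y(\lfloor(q-p)P\rfloor)^{r_q},\qquad r_q=\rk\gr_F^qV.
\]

We claim that $H^1(Y,\cO_Y(\lfloor c\pi^*H\rfloor))=0$ for $c\in\frac1N\ZZ$. Locally on $\PP^n$, extract an $N$-th root of an equation of $H$. This gives a smooth variety. The normalization of its pull-back to $Y$ is proper and birational over it, and has quotient singularities, which are rational. The direct image on $Y$ of the structure sheaf of this normalization is $\bigoplus_{0\leq k<N}\cO_Y(\lfloor k\pi^*H/N\rfloor)$. Hence $R\pi_*\cO_Y(\lfloor c\pi^*H\rfloor)=\cO_{\PP^n}(\lfloor c\rfloor)$, and the claim follows since $n\geq2$.

Removing a subset of codimension $\geq3$ does not change $H^1$ of a line bundle, so $H^1(Y^\circ,F^{>p}V^p)=0$. The basis of $\gr^p_FV^p$ therefore lifts to sections of $F^pV^p$ on $Y^\circ$. These sections extend to $\CC^n$. Taken for all $p$, they form a basis of $V$ in codimension one, hence everywhere. This basis is orthogonal for $\nu_o$. Each lift satisfies $\nu_i\geq p$, while their exterior product has norm $\sum pr_p$. The basis is thus orthogonal for $\nu_i$.
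\end{proof}

\subsection{}\label{sub:birkhoff}
Let $V$ be as in theorem \ref{th:birkhoff}. We may assume that $V$ is irreducible and $n\geq2$. Let $\pi:Y\to\PP^n$ be given by (M1). The given lattice defines a reflexive extension of $V$ to $\PP^n$. On its pull-back modulo torsion, $\nabla$ takes values in $\Omega^1_Y(\log D)(P)$, with $P=m\pi^*H$. Hence $P$ bounds the poles of the irregular values, and \S\ref{sec:construction} applies.

Let $\nu$ be a normalized minimizer for an ample class. By \S\ref{sub:main} and lemma \ref{lem:split}, $V$ has a basis $(e_i)$ over $\CC[x]$ which is orthogonal for $\nu_o$ and for $\nu_v$, where $v=\ord_H/m$. At this valuation there is a single coarse class and $v(a)\geq-1$ for all $a$. Admissibility therefore implies that the lattice $\{\nu_v\geq0\}$ is stable under the $x_1^{1-m}\nabla_{\partial_k}$. This lattice has a basis of the form $(x_1^{-w_i}e_i)$, which proves theorem \ref{th:birkhoff}.\qed

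\section{Proof of theorem \ref{th:weyl} (first part)}\label{sec:first}

\subsection{}\label{sub:generic}
Let $\Lambda\subset\CC^{2n}$ be the characteristic cone of $M$ for the Bernstein filtration. For $x\neq0$, the equation $\xi=d\varphi(x)$ imposes $n$ independent conditions on a quadratic form $\varphi$. As $\dim\PP(\Lambda)=n-1$, the Lagrangian subspace $\xi=d\varphi(x)$ meets $\Lambda$ only at $0$ for a general $\varphi$. After a linear symplectic change of generators, we may thus assume that $\Lambda\cap\{x=0\}=\{0\}$.

Then $M$ is finite over $\CC[x]$. It is therefore a flat bundle $V$ on $\CC^n$, whose rank is the multiplicity of $M$. Any good filtration defines a lattice along $H$ which is stable under the $x_1^{-1}\partial_k$. So theorem \ref{th:birkhoff} applies with $m=2$, and
\[
F_lM=\Bigl\{\sum f_ie_i\Bigm|\deg f_i+w_i\leq l\Bigr\}
\]
is a good filtration. Its graded module is free of finite rank over $\CC[x]$, hence Cohen--Macaulay. This proves \ref{th:weyl}(1).

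The operators $q_j$ need not preserve the subspace $\{x=0\}$. To prove (2), we will characterize suitable filtrations by numbers which can be read on the module itself. From now on $M=V$ is simple, $n\geq2$ and $m=2$, and we keep the notation of \S\ref{sub:birkhoff}.

\subsection{}\label{sub:line}
Let $\ord_H/\mu_j$, with $2=\mu_1>\dots>\mu_k>0$, be the nontrivial elements of $\Sigma$ which are proportional to $\ord_H$. Put $\deg=-\ord_H$. We replace the $j$-th norm by the \emph{degree function} $d_j$ obtained by multiplying it by $-\mu_j$, so that $d_j(fu)=\deg f+d_j(u)$. We also put $\mu_{k+1}=0$, and we let $d_{k+1}$ be the opposite of the norm of $V^{\DM}$ along $H$. This last function is fixed. We call $d=(d_1,\dots,d_k)$ admissible, or normalized, if the corresponding norms are.

Let $\|d_j-d_{j+1}\|^2$ be the sum of the squares of the values of $d_j-d_{j+1}$ on a common orthogonal basis. Let $E$ be the filtered sheaf on $(\PP^n,H)$ defined by $d_1$, and identify its characteristic classes with numbers. We say that $d_1$ is \emph{split} if some basis of $V$ over $\CC[x]$ is orthogonal for it. Put
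\[
J(d)=\ch_2(E)-\sum_{j=1}^k\frac{\|d_j-d_{j+1}\|^2}{\mu_j-\mu_{j+1}}.
\]
Finally, let $h$ be the pull-back to $\cY$ of the hyperplane class.

\begin{lemma}\label{lem:bott}
Let $\nu$ be a normalized family. Let $G$ be the sheaf \eqref{eq:G} formed with $\nu_o$ and $d_1$ on a cover of $\PP^n$, for $P=2H$, its Chern numbers being divided by the degree of the cover. Then
\[
2\ch_2(\nu)\cdot h^{n-1}=J(d)-\ch_2(G).
\]
\end{lemma}

\begin{proof}
The class $h^{n-1}$ is represented by the inverse image of a general line $\ell\subset\PP^n$. This surface is a toric blow-up of $\ell\times\PP^1$. We apply Bott's residue formula for the action of $\CC^*$; it holds for filtered bundles, as one sees on a cover. The fibre $\lambda=\infty$ contributes $0$. The other fixed components are $k$ points and the strict transform of $\ell\times\{0\}$.

The $j$-th point corresponds to the cone spanned by $(1,\mu_j)$ and $(1,\mu_{j+1})$. The product of its tangent weights is $-1/(\mu_j-\mu_{j+1})$. The weights of the fibre there are the values of $(d_{j+1}-d_j)/(\mu_j-\mu_{j+1})$ on a common orthogonal basis. The contribution of this point to $2\ch_2$ is thus $-\|d_j-d_{j+1}\|^2/(\mu_j-\mu_{j+1})$.

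The fixed curve has self-intersection $-2$. On it, the summand of weight $p$ has rank $r_p$ and degree $\delta_p-2pr_p$, where $\delta_p=\deg\gr^p_FE$. The contribution of the curve is
\[
\sum_p\bigl(2p(\delta_p-2pr_p)+2p^2r_p\bigr)=\sum_p(2p\delta_p-2p^2r_p)=\ch_2(E)-\ch_2(G).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:extremal}
There exists a normalized admissible $d$ with the following property: if $d'$ is normalized and admissible and $J(d')\geq J(d)$, then $d'_1$ is split.
\end{proposition}

\begin{proof}
Let $A$ be ample on $\cY$. For a rational $\varepsilon>0$, let $\nu^\varepsilon$ be a minimizer for the ample class $h+\varepsilon A$. By lemma \ref{lem:min}, each function $\Delta(\nu)\cdot h^{n-1-i}A^i$ is bounded below. Hence $\Delta(\nu^\varepsilon)\cdot h^{n-1}$ tends to the minimum of $\Delta(\nu)\cdot h^{n-1}$ when $\varepsilon\to0$. By lemma \ref{lem:cell}, for small $\varepsilon$ this minimum is attained at a point $\nu$ of the cell of $\nu^\varepsilon$. We normalize $\nu$, and we let $d$ be the corresponding tuple. As $\Delta=-2r\ch_2$ for normalized families, $\nu$ maximizes $\ch_2(\nu)\cdot h^{n-1}$ among the admissible ones.

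By \S\ref{sub:birkhoff}, and since reindexing preserves orthogonal bases, some basis of $V$ over $\CC[x]$ is orthogonal for $\nu_o$ and $d_1$. The sheaf $G$ of lemma \ref{lem:bott} is then a sum of rational powers of $\cO(1)$. So $\ch_2(G)\geq0$, and
\[
2\ch_2(\nu)\cdot h^{n-1}\leq J(d).
\]

Let $d'$ be as in the statement, and let $E'$ be the filtered sheaf defined by $d'_1$. Let $F^p$ be the part of slopes $\geq2p$ in its Harder--Narasimhan filtration. This defines a normalized norm $\nu'_o$. Admissibility of $d'_1$ means that each $\partial_i$ maps $E'$ to $E'(1)$. The induced linear map $F^p\to(E'/F^{p-1})(1)$ vanishes for reasons of slopes, so $\nu'_o$ is admissible. Complete $\nu'_o$ and $d'$ to an admissible family $\nu'$ with the remaining norms of $\nu$, and let $G'$ be the corresponding sheaf. Then
\[
J(d')-\ch_2(G')=2\ch_2(\nu')\cdot h^{n-1}\leq2\ch_2(\nu)\cdot h^{n-1}\leq J(d)\leq J(d').
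\]
Hence $\ch_2(G')\geq0$. By construction, the summands of $\gr V$ are semistable of slope $0$. Lemma \ref{lem:split}, applied on $\PP^n$ with the zero Higgs field, shows that $d'_1$ is split.
\end{proof}

\section{Proof of theorem \ref{th:weyl} (continued)}\label{sec:continued}

\subsection{}
We first express admissibility in terms of the action of differential operators. Let $\wh K$ be the completion of $K=\CC(x)$ along $H$, and let $V_K\otimes L=\bigoplus V_a$ be as in \S\ref{sub:admissible}. We have $\deg a\leq2$, and $\deg\partial_if\leq\deg f-1$ for $f\in L$. The operators $\eta_{a,i}=\partial_i-\partial_i(a)$ commute for a fixed $a$.

Fix $j\leq k$ and put $\mu=\mu_j$. The coarse classes are defined by $\deg(a-b)\leq\mu$. A degree function is admissible at $\ord_H/\mu$ if and only if the $V_C$ are orthogonal and $\eta_{a,i}$ has degree $\leq\mu-1$ on $V_C$ for $a\in C$. For $d_{k+1}$, all the $V_a$ are orthogonal and $\eta_{a,i}$ has degree $\leq-1$ on $V_a$.

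For $Q=\sum f_\alpha\eta_a^\alpha$ in the ring $L\langle\partial\rangle$, put
\[
\omega_a(Q)=\max_\alpha\bigl(\deg f_\alpha+|\alpha|(\mu-1)\bigr),\qquad\omega_j(Q)=\max_a\omega_a(Q).
\]
Since $\mu\geq0$, we have $\omega_a(QQ')\leq\omega_a(Q)+\omega_a(Q')$. Moreover $\omega_a$ depends only on the class $C$ of $a$, and $\omega_j$ is Galois-invariant.

\begin{lemma}\label{lem:operators}
A degree function is admissible at $\ord_H/\mu_j$ if and only if each $Q\in K\langle\partial\rangle$ acts with degree $\leq\omega_j(Q)$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Assume that it holds. It extends to $\wh K\langle\partial\rangle$ by continuity. Choose an orthogonal basis $(b_l)$ of $L$ over $\wh K$. Its dual basis for the trace satisfies $\deg b_l^*=-\deg b_l$. The identity $Q=\sum b_l\tr(b_l^*Q)$ gives the bound for $Q\in L\langle\partial\rangle$ acting on $V_K\otimes\wh K$. Applying this to the operators $Qb_l$, we get the bound on $V_K\otimes L$.

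Let $\cB_C$ be the completion of $L\langle\partial\rangle$ for $\omega_a$, $a\in C$, and let $\cB\subset\prod\cB_C$ be its completion for $\omega_j$. Then $\cB$ acts on $V_K\otimes L$ with the same bound. It acts on $V_C$ through $\cB_C$, as one sees with the equivalent degree function $d_{k+1}$. It is now enough to show that $\cB$ contains the idempotents $1_C$. Indeed, $\omega_j(1_C)=0$ and $\omega_j(1_C\eta_{a,i})=\mu-1$ for $a\in C$.

Assume that $\cB$ contains the idempotent $1_T$ of a set $T$ of at least two classes. Let $\delta>\mu$ be the maximum of $\deg(b-a)$ for $a,b$ in these classes, and let $a,b$ attain it. Put $\vartheta=\sum x_i\partial_i$ and
\[
R=1_T\cdot\bigl(\vartheta(b-a)\bigr)^{-1}\bigl(\vartheta-\vartheta(a)\bigr).
\]
For $c\in C\in T$ we have $\vartheta=\vartheta(c)+\sum x_i\eta_{c,i}$. In $\cB_C$, the element $R$ is thus congruent to $\vartheta(c-a)/\vartheta(b-a)$ modulo elements of negative degree. These scalars have degree $\leq0$, and both $0$ and $1$ occur among their residue classes. By interpolation, some polynomial $R'$ in $R$, without constant term, is congruent to $0$ or $1$ in each $\cB_C$, both cases occurring in $T$. The iteration $R'\mapsto3R'^2-2R'^3$ converges to the idempotent of a proper nonempty subset of $T$. We conclude by induction.
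\end{proof}

\begin{lemma}\label{lem:invariance}
Let $q\in\cA_n$ have Bernstein degree $\leq2$ and act locally finitely on $M$. Then $q$ has degree $\leq0$ for $d_{k+1}$, and $\omega_j([q,Q])\leq\omega_j(Q)$ for all $Q$ and all $j\leq k$.
\end{lemma}

\begin{proof}
Fix $a$, and write
\[
q=f_0+\sum f_i\eta_{a,i}+\sum c_{il}\eta_{a,i}\eta_{a,l},\qquad c_{il}\in\CC,\quad\deg f_i\leq1\ \text{ for }i\geq1.
\]
On $V_a$, the operator $q-f_0$ has degree $\leq0$ for $d_{k+1}$. Choose $u\in M$ with a nonzero component in $V_a$. If $\deg f_0>0$, then $d_{k+1}(q^lu)$ tends to $+\infty$ with $l$, which contradicts local finiteness. So $\deg f_0\leq0$, and the first assertion follows. The same expression, together with $0\leq\mu\leq2$, gives $\omega_a([q,f])\leq\deg f$ for $f\in L$, and $\omega_a([q,\eta_{a,i}])\leq\mu-1$. The second assertion follows by the Leibniz rule.
\end{proof}

\subsection{}
Let $d$ be given by proposition \ref{prop:extremal}. Consider the finite-dimensional spaces
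\[
F_{j,c}=\{u\in M\mid d_j(u)\leq c\},\qquad1\leq j\leq k+1,\quad c\in\RR.
\]
Their jumps form a discrete set of rational numbers. For some constant $c_0$, and for $j\leq k$, they satisfy
\begin{equation}\label{eq:closed}
F_{k+1,c-c_0}\subset F_{j,c}\subset F_{k+1,c+c_0},\qquad QF_{j,c}\subset F_{j,c+\omega_j(Q)}\quad(Q\in\cA_n).
\end{equation}

The operator $q_1$ generates an algebraic action of $\CC$ or $\CC^*$ on $M$. By lemma \ref{lem:invariance}, this group preserves the $F_{k+1,c}$, and its action by conjugation on $\cA_n$ preserves the $\omega_j$. Translate all the $F_{j,c}$ simultaneously, and take their limits in the Grassmannians when the parameter tends to infinity. The limits are filtrations stable under $q_1$, and they satisfy the closed conditions \eqref{eq:closed}. Repeat this with $q_2,\dots,q_s$. The commutation hypothesis ensures that stability under the earlier operators is kept. We obtain filtrations $F'_{j,c}$ which are stable under all the $q_i$, satisfy \eqref{eq:closed}, and are such that $F'_{k+1,c}=F_{k+1,c}$ and
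\begin{equation}\label{eq:dims}
\dim F'_{j,c}=\dim F_{j,c},\qquad\dim(F'_{j,c}\cap F'_{l,b})\geq\dim(F_{j,c}\cap F_{l,b}).
\end{equation}

By \eqref{eq:closed}, the Rees module $\bigoplus_{l\in\ZZ}F'_{j,c+l}$ defines a coherent torsion-free sheaf $\cF_{j,c}$ on $\PP^n$ which extends $V$. The stalks of these sheaves at the generic point of $H$ define a degree function $d'_j$. Explicitly, $d'_j(u)\leq c$ if and only if $gu\in F'_{j,c+\deg g}$ for some nonzero polynomial $g$. We check three properties of $d'$.

\emph{The tuple $d'$ is admissible.} For $Q\in\cA_n$, write $Qg^{-1}=g^{-l}Q'$ with $Q'\in\cA_n$. Then $\omega_j(Q')\leq\omega_j(Q)+(l-1)\deg g$. Since $Qu=g^{-l}Q'(gu)$, it follows from \eqref{eq:closed} that $Q$ has degree $\leq\omega_j(Q)$ for $d'_j$. The same then holds on $K\langle\partial\rangle$, and lemma \ref{lem:operators} applies.

\emph{Each $q_i$ has degree $\leq0$ for $d'_1$.} This follows from $gq_iu=q_i(gu)-[q_i,g]u$ and from $\omega_1([q_i,g])\leq\deg g$.

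\emph{The tuple $d'$ is normalized and $J(d')\geq J(d)$.} Fix $j$. Let $E$ and $E'$ be the filtered sheaves on $\PP^n$ defined by $d_j$ and $d'_j$, and let $E_c$ and $E'_c$ be their reflexive sheaves of sections of degree $\leq c$. By \eqref{eq:dims}, the sheaves $E_c$ and $\cF_{j,c}$ have the same Hilbert polynomial. As $E'_c=\cF_{j,c}^{**}$, we get $c_1(E'_c)=c_1(E_c)$ and $\ch_2(E'_c)\geq\ch_2(E_c)$. On a general plane we have the formula of Iyer and Simpson \cite{IS}
\[
\ch(E)\cdot\int_0^1e^{-cH}\,dc=\int_0^1e^{-cH}\ch(E_c)\,dc,
\]
and likewise for $E'$. Hence $c_1(E')=c_1(E)=0$, which means that $d'_j$ is normalized, and $\ch_2(E')\geq\ch_2(E)$.

It remains to compare the distances. Let $\Lambda_{j,c}$ be the lattice $\{d_j\leq c\}$ at the generic point of $H$, and let $\ell_{jl}(c,b)$ be the length of $\Lambda_{j,c}/(\Lambda_{j,c}\cap\Lambda_{l,c+b})$. A computation in a common orthogonal basis gives
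\[
\|d_j-d_l\|^2=2\int_0^\infty\!\!\int_0^1\bigl(\ell_{jl}(c,b)+\ell_{lj}(c,b)\bigr)\,dc\,db.
\]
Moreover, for integers $t\to+\infty$,
\[
\dim F_{j,c+t}-\dim(F_{j,c+t}\cap F_{l,c+b+t})=\ell_{jl}(c,b)\,\frac{t^{n-1}}{(n-1)!}+O(t^{n-2}).
\]
The same formulas hold for $F'$ and $d'$. By \eqref{eq:dims} we get $\|d'_j-d'_{j+1}\|\leq\|d_j-d_{j+1}\|$, so $J(d')\geq J(d)$.

Proposition \ref{prop:extremal} now shows that $d'_1$ is split. Put $F_lM=\{u\in M\mid d'_1(u)\leq l\}$ for $l\in\ZZ$. As $d'_1$ is admissible, the $x_i$ and $\partial_i$ send $F_l$ to $F_{l+1}$. As it is split, $\gr^FM$ is free of finite rank over $\CC[x]$. So $F$ is a Cohen--Macaulay good filtration, and it is stable under $q_1,\dots,q_s$.\qed

\begin{thebibliography}{99}

\bibitem{AHL} D.~Arapura, F.~Hao and H.~Li, \emph{Vanishing theorems for parabolic Higgs bundles}, Math. Res. Lett. \textbf{26} (2019); arXiv:1801.02562.

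\bibitem{Bj89} J.-E.~Bj\"ork, \emph{The Auslander condition on Noetherian rings}, Lect. Notes in Math., vol.~1404, Springer, 1989, 137--173.

\bibitem{Bj93} J.-E.~Bj\"ork, \emph{Analytic $\cD$-modules and applications}, Kluwer, 1993.

\bibitem{BSY} P.~Bressler, M.~Saito and B.~Youssin, \emph{Filtered perverse complexes}, Math. Res. Lett. \textbf{5} (1998); arXiv:alg-geom/9607020.

\bibitem{ESY} H.~Esnault, C.~Sabbah and J.-D.~Yu, \emph{$E_1$-degeneration of the irregular Hodge filtration}, J. reine angew. Math. \textbf{729} (2017), 171--227.

\bibitem{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{IS} J.~Iyer and C.~Simpson, \emph{The Chern character of a parabolic bundle, and a parabolic Reznikov theorem in the case of finite order at infinity}, arXiv:math/0612144.

\bibitem{KMM} Y.~Kawamata, K.~Matsuda and K.~Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. \textbf{10} (1987), 283--360.

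\bibitem{Ke} K.~Kedlaya, \emph{Good formal structures for flat meromorphic connections, II: excellent schemes}, J. Amer. Math. Soc. \textbf{24} (2011), 183--229.

\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lect. Notes in Math., vol.~339, Springer, 1973.

\bibitem{LSZ} G.~Lan, M.~Sheng and K.~Zuo, \emph{Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups}, J. Eur. Math. Soc. \textbf{21} (2019), 3053--3112.

\bibitem{La04} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004), 251--276.

\bibitem{La14} A.~Langer, \emph{Semistable modules over Lie algebroids in positive characteristic}, Doc. Math. \textbf{19} (2014), 509--540.

\bibitem{Langton} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975), 88--110.

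\bibitem{Mo06} T.~Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque \textbf{309} (2006).

\bibitem{Mo11} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem{Mo21} T.~Mochizuki, \emph{Good wild harmonic bundles and good filtered Higgs bundles}, SIGMA \textbf{17} (2021), paper 068.

\bibitem{Ni} N.~Nitsure, \emph{Moduli space of semistable pairs on a curve}, Proc. London Math. Soc. \textbf{62} (1991), 275--300.

\bibitem{Sa99} C.~Sabbah, \emph{Harmonic metrics and connections with irregular singularities}, Ann. Inst. Fourier \textbf{49} (1999), 1265--1291.

\bibitem{Sa18} C.~Sabbah (with the collaboration of J.-D.~Yu), \emph{Irregular Hodge theory}, M\'em. Soc. Math. France \textbf{156} (2018).

\bibitem{Saito} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS \textbf{24} (1988), 849--995.

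\bibitem{Si90} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990), 713--770.

\bibitem{Si10} C.~Simpson, \emph{Iterated destabilizing modifications for vector bundles with connection}, Contemp. Math. \textbf{522} (2010), 183--206.

\end{thebibliography}

\end{document}
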